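\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\f}{\mathbf f}
\newcommand{\cz}{\mathcal Z}
\newcommand{\co}{\mathcal O}
\newcommand{\ce}{\mathcal E}
\newcommand{\B}{\mathbf B}
\newcommand{\E}{\mathbf E}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bp}{\mathbf p}
\newcommand{\bL}{\mathbf L}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ir}{{}_ir}
\newcommand{\sect}[1]{\bigskip\centerline{\bf #1}\medskip}
\newcommand{\nd}[1]{\medskip\noindent{\bf #1}}

\title[Kac--Moody canonical bases]{Convex orders, PBW bases and Kac--Moody canonical bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lin, Xiao and Zhang obtained the canonical basis in symmetric affine type from a PBW basis by a triangularity argument. We extend this construction to every symmetrizable Kac--Moody algebra. For each convex order we build root vectors and an almost orthonormal PBW basis over $\Z[v,v^{-1}]$. Real roots contribute divided powers, isotropic roots contribute Schur functions, and each ray of roots of negative norm contributes a free monoid. The PBW basis is unitriangular to a monomial basis, and the bar-invariant basis that it determines is the canonical basis, signs included. In symmetric type, which covers all wild quivers, the transition coefficients are nonnegative.
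\end{abstract}

\maketitle

\sect{0. Introduction}

\nd{0.1} Let $U^+$ be the positive part of a quantized enveloping algebra. In finite type, Lusztig [L1] obtains its canonical basis by linear algebra. One needs an integral PBW basis on which the bar involution is unitriangular. The canonical basis is then the unique bar-invariant basis congruent to it modulo $v^{-1}$. Lin, Xiao and Zhang [LXZ] carried this out in symmetric affine type, with a PBW basis built from representations of a tame quiver and from Schur functions. Their main results [LXZ, 9.4.5, 9.4.7] identify the resulting bar-invariant $\Q[v,v^{-1}]$-basis with the canonical basis.

\nd{0.2} Much is now known in affine type. The PBW bases of [BCP] and [BN] come from the braid group action, and [BN] treats all affine types. The Hall algebra approach was developed further by Xiao, Xu and Zhao [XXZ]. Xiao and Xu [XX] extended it to the non-symmetric affine types, in general up to sign. Monomial bases are studied in [SZ]. Positivity of the transition matrix in symmetric affine type is due to McNamara [M] for convex orders, and to Wu and Xiao [WX] for the basis coming from a tame quiver.

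In indefinite type, the braid group gives PBW bases of the subalgebras $U^+(w)$ (see [L2, Ki]), but these involve only real roots. Lyndon words give PBW bases over $\Q(v)$ [Kh], with no statement about the canonical basis. The closest earlier result is that of Tingley and Webster [TW, Theorem D]. They parametrize the simple modules of any Khovanov--Lauda--Rouquier (KLR) algebra by tuples of semicuspidal modules, and note that these are not well understood beyond affine type. As far as we know, no PBW basis of all of $U^+$ with the properties in 0.1 has been given in indefinite type.

\nd{0.3} We construct such a basis for every Cartan datum and every convex order (Theorem 6.1). It is an almost orthonormal basis over $\Z[v,v^{-1}]$, indexed by functions on the positive roots counted with multiplicities. It is unitriangular to a monomial basis and to the canonical basis, with no ambiguity of sign, and the coefficients of canonical basis elements are nonnegative in symmetric type. The main new point concerns the roots of negative norm. Along a ray of such roots, the PBW elements are closed under multiplication and form a \emph{free monoid}. The same description holds for the semicuspidal simple KLR modules (Corollary 5.2).

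As in [LXZ], the construction does not assume that the canonical basis exists. We do not obtain closed formulas for the generators of the free monoids; they are produced by a finite algorithm. For a tame quiver with non-homogeneous tubes we do not claim that our PBW basis equals that of [LXZ].

\nd{0.4} Section 1 contains two lemmas of linear algebra. In Section 2 we factor the integral form along a convex order. This is an algebraic form of the Harder--Narasimhan recursion of Reineke [R], and it is close to the decompositions in [TW] and [N]. In Section 3 we deduce that a bar-invariant almost orthonormal basis exists. This fact is due to Kashiwara [K] and Lusztig [L2]; we reprove it to keep the construction independent. The comparison of left and right ideals used there goes back to [K], and a proof of the existence of crystal bases without the grand loop was recently given by Han [H]. Section 4 constructs and describes the root vectors. The freeness found there has analogues for Lie algebras [Kac, 11.12], quivers with loops [L4, Bo] and BPS algebras [DHS]. In Section 5 we determine the signs. Section 6 contains the main theorem and the relation with wild quivers.

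\sect{1. Almost orthonormal bases}

\nd{1.1} We follow [L2, Chapter 1]. Let $(I,\cdot)$ be a Cartan datum and $v_i=v^{i\cdot i/2}$. Let $\f=U^+=\bigoplus_{\nu\in\N[I]}\f_\nu$ be the corresponding $\Q(v)$-algebra, with generators $\theta_i$. We write $|x|$ for the weight of $x$. Put $\cz=\Z[v,v^{-1}]$, and let $\f_\cz$ be the $\cz$-algebra generated by the divided powers $\theta_i^{(n)}$. For a subspace $V$ put $V_\cz=V\cap\f_\cz$. The bar involution fixes each $\theta_i$ and inverts $v$.

The coproduct $r$ satisfies $r(\theta_i)=\theta_i\otimes1+1\otimes\theta_i$ and is multiplicative for
\[(x_1\otimes x_2)(y_1\otimes y_2)=v^{|x_2|\cdot|y_1|}x_1y_1\otimes x_2y_2.\]
It is defined over $\cz$. For $\sigma=(\beta_1,\dots,\beta_l)$, let $r_\sigma$ be the component of the iterated coproduct in $\f_{\beta_1}\otimes\dots\otimes\f_{\beta_l}$, and put $\f_\sigma=\f_{\beta_1}\cdots\f_{\beta_l}$. There is a nondegenerate symmetric form with
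\[(x,y_1\cdots y_l)=(r_\sigma x,y_1\otimes\dots\otimes y_l)\quad(y_j\in\f_{\beta_j}),\qquad
(\theta_i^{(n)},\theta_i^{(n)})=\prod_{s=1}^n(1-v_i^{-2s})^{-1}.\]
We expand rational functions in powers of $v^{-1}$. The formulas above give $(\f_\cz,\f_\cz)\subset\Z((v^{-1}))$. Reversal of monomials preserves the form, the bar involution and $\f_\cz$.

The twisted derivations $\ir$ and $r_i$ send $\theta_j$ to $\delta_{ij}$ and satisfy
\[\ir(xy)=\ir(x)y+v^{i\cdot|x|}x\,\ir(y),\qquad r_i(xy)=v^{i\cdot|y|}r_i(x)y+x\,r_i(y).\]
They commute. Multiplied by $(1-v_i^{-2})^{-1}$, they are the adjoints of left and right multiplication by $\theta_i$.

\nd{1.2} Put $\co=\Z[[v^{-1}]]$, and write $a\equiv b$ if $a-b\in v^{-1}\co$. A family $(e_j)$ is \emph{almost orthonormal} if $(e_j,e_k)\equiv\delta_{jk}$. The Gram matrix of a finite such family is invertible over $\co$. A $\cz$-submodule of $\f_{\nu,\cz}$ is \emph{based} if it has an almost orthonormal $\cz$-basis of bar-invariant elements. We call such a basis \emph{good}.

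\nd{Lemma 1.1} {\sl Let $(e_j)$ be a finite almost orthonormal family.

{\rm(a)} If $z=\sum c_je_j$ with $c_j=\overline{c_j}\in\cz$, and $(z,z)\equiv1$, then $z=\pm e_j$ for some $j$. So if $M\subset M'$ are based, a good basis of $M$ is, up to signs, part of a good basis of $M'$.

{\rm(b)} Let $S$ be a set of indices. For $j\notin S$, the component of $e_j$ orthogonal to $\{e_k\mid k\in S\}$ is $e_j-\sum_{k\in S}g_{jk}e_k$ with $g_{jk}\equiv0$. These components are almost orthonormal.}

\nd{Proof.} (a) Let $d$ be the largest degree of a $c_j$. The coefficient of $v^{2d}$ in $(z,z)$ is a nonzero sum of squares, so $d=0$. By bar-invariance the $c_j$ are integers, and $\sum c_j^2=1$. For (b), invert the Gram matrix of $(e_k)_{k\in S}$. \qed

\nd{Lemma 1.2} {\sl Let $M$ have a good basis $B$, and let $c_1,\dots,c_t\in\f_{\nu,\cz}$ be bar-invariant. Suppose that their components $c_j^\perp$ orthogonal to $M$ are almost orthonormal. Then $B$ extends to a good basis of $M+\sum\cz c_j$ by elements $b_j\in c_j+M$ with $b_j-c_j^\perp\in\sum_{b\in B}v^{-1}\co\,b$.}

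\nd{Proof.} Write $c_j=c_j^\perp+\sum g_{jb}b$. Inverting the Gram matrix shows that $g_{jb}\in\Z((v^{-1}))$. Let $h_{jb}$ be the unique bar-invariant element of $\cz$ with $h_{jb}\equiv g_{jb}$, and take $b_j=c_j-\sum h_{jb}b$. \qed

\sect{2. The integral factorization arising from a convex order}

\nd{2.1} A \emph{convex order} is a total preorder $\preceq$ on $\N[I]\setminus\{0\}$ with two properties: $\beta\sim\gamma$ if and only if $\beta$ and $\gamma$ are proportional; and $\beta\prec\gamma$ implies $\beta\prec\beta+\gamma\prec\gamma$. Thus a sum of weights $\preceq\alpha$ is $\preceq\alpha$, and it is $\sim\alpha$ only if every summand is.

For example, choose real numbers $\phi(i)$ that are linearly independent over $\Q$, and compare the slopes $\phi(\beta)/\hgt\beta$. In particular, for $i\ne k$ there is a convex order in which $i$ is largest and $k$ is smallest.

Fix a convex order. A weight $\beta\ne0$ is a \emph{prefix} of $x\in\f_\nu$ if $r_{(\beta,\nu-\beta)}x\ne0$. Put
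\[J_\nu=\sum_{\beta\succ\nu}\f_\beta\f_{\nu-\beta},\qquad
C_\nu=J_\nu^\perp=\{x\in\f_\nu\mid\text{all prefixes of $x$ are }\preceq\nu\}.\]
A \emph{type} of weight $\nu$ is a sequence $\tau=(\nu_1\succ\dots\succ\nu_k)$ with sum $\nu$. Put $C_\tau=C_{\nu_1}\cdots C_{\nu_k}$. We say that $\beta$ \emph{exceeds} $\gamma$ if $\beta\succ\gamma$, or if $\beta\sim\gamma$ and $\hgt\beta>\hgt\gamma$. We order the types of weight $\nu$ lexicographically by this relation. The smallest one is $(\nu)$.

\nd{Lemma 2.1} {\sl Let $x_j\in C_{\nu_j}$. Then $r_\tau(x_1\cdots x_k)=x_1\otimes\dots\otimes x_k$, and $r_{\tau'}(x_1\cdots x_k)=0$ for $\tau'>\tau$.}

\nd{Proof.} A prefix of $xy$ is a prefix of $x$, a prefix of $y$, or a sum of one of each. So all prefixes of $y=x_2\cdots x_k$ are $\prec\nu_1$, and a prefix $\beta\succeq\nu_1$ of $x_1y$ can only come from $r(x_1)(1\otimes y)$. Hence no prefix of $x_1y$ exceeds $\nu_1$, and $r_{(\nu_1,\nu-\nu_1)}(x_1y)=x_1\otimes y$. Now use induction on $k$. \qed

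\nd{2.2} Put $F_{>\tau}=\sum_{\tau'>\tau}C_{\tau'}$, and define $F_{\ge\tau}$ similarly. Let $m$ denote multiplication.

\nd{Proposition 2.2} {\sl {\rm(1)} The sum $\f_\nu=\bigoplus_\tau C_\tau$ is direct and orthogonal, $J_\nu=F_{>(\nu)}$, and $m:\bigotimes_jC_{\nu_j}\to C_\tau$ is an isometric isomorphism.

{\rm(2)} Let $\pi:\f_\nu\to C_\nu$ be the orthogonal projection. The projection onto $C_\tau$ is $m\circ\pi^{\otimes k}\circ r_\tau$, so that
\[\pi=\mathrm{id}-\sum_{\tau\ne(\nu)}m\circ\pi^{\otimes k}\circ r_\tau.\tag{2.1}\]
These projections preserve $\f_\cz$. Moreover $C_{\tau,\cz}$ is spanned by products of elements of the modules $C_{\nu_j,\cz}=\pi(\f_{\nu_j,\cz})$.

{\rm(3)} If $y_j\in\f_{\nu_j}$, then $y_1\cdots y_k\in\pi(y_1)\cdots\pi(y_k)+F_{>\tau}$. Hence $F_{>\tau}=\sum_{\tau'>\tau}\f_{\tau'}$, and this space is bar-stable.}

\nd{Proof.} By Lemma 2.1, $C_\tau\perp\f_{\tau'}$ for $\tau'>\tau$, and
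\[(x_1\cdots x_k,y_1\cdots y_k)=\prod_j(x_j,y_j)\qquad(x_j\in C_{\nu_j},\ y_j\in\f_{\nu_j}).\tag{2.2}\]
We use induction on $\hgt\nu$. The form is then nondegenerate on $W=\bigoplus_{\tau\ne(\nu)}C_\tau$, and $W\subset J_\nu$. For (1) it remains to show that $W^\perp\subset C_\nu$.

Let $0\ne x\in W^\perp$, and let $\beta$ be the prefix of $x$ that exceeds all the others. Suppose that $\beta\succ\nu$. Write $r_{(\beta,\nu-\beta)}x=\sum x'_s\otimes x''_s$ with both families linearly independent. By coassociativity, each prefix of $x'_s$ is a prefix of $x$, so $x'_s\in C_\beta$. If $\gamma$ is a prefix of $x''_s$, then $\beta+\gamma$ is a prefix of $x$, so $\gamma\prec\beta$. By induction there are $y\in C_\beta$, a type $\tau'$ and $z\in C_{\tau'}$ with
\[(x,yz)=\sum(x'_s,y)(x''_s,z)\ne0.\]
The first entry of $\tau'$ is then a prefix of some $x''_s$, so it is $\prec\beta$. Hence $yz\in W$, a contradiction. This proves (1).

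The formula for the projection follows from (2.2), and integrality follows from (2.1) by induction. For (3), the components of $y_1\cdots y_k$ of type less than $\tau$ vanish by orthogonality, and (2.2) gives the component of type $\tau$. \qed

\sect{3. A bar-invariant basis}

\nd{3.1} We prove by induction on $\hgt\nu$ that $\f_{\nu,\cz}$ is based. This is clear if $\nu$ is a multiple of a simple root, and then $J_\nu=0$. Let $\nu$ be any other weight. We assume that the results of 3.1 and 3.2 hold in weights $\beta$ of smaller height, and we choose good bases $B_\beta$ of $\f_{\beta,\cz}$.

\nd{Lemma 3.1} {\sl For every convex order and every type $\tau$ of weight $\nu$, the module $(F_{>\tau})_\cz$ is based. In particular $J_{\nu,\cz}$ is based.}

\nd{Proof.} For $\beta$ of smaller height, $J_{\beta,\cz}$ is spanned by a subset of $B_\beta$, by Lemma 1.1(a). By Lemma 1.1(b), the $\pi(b)$ with $b\in B_\beta\setminus J_\beta$ form an almost orthonormal $\cz$-basis of $C_{\beta,\cz}$.

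For $\tau\ne(\nu)$ and $\bc=(b_1,\dots,b_k)$ with $b_j\in B_{\nu_j}\setminus J_{\nu_j}$, put
\[E^\bc=\pi(b_1)\cdots\pi(b_k).\]
By Proposition 2.2 these elements form an almost orthonormal $\cz$-basis of $C_{\tau,\cz}$. Also $E^\bc$ is the component of the bar-invariant element $b_1\cdots b_k$ orthogonal to $F_{>\tau}$. Apply Lemma 1.2, with descending induction on $\tau$. We obtain a good basis of each $(F_{\ge\tau})_\cz$, made of elements
\[\ce^\bc\in E^\bc+\sum_{\operatorname{type}\bc'>\operatorname{type}\bc}v^{-1}\Z[v^{-1}]\,E^{\bc'}.\tag{3.1}\]
\qed

\medskip
Put $L_i=\theta_i\f\cap\f_{\nu,\cz}$ and $R_i=\f\theta_i\cap\f_{\nu,\cz}$. Suppose that $L_i\ne0$, and take an order in which $i$ is largest. The types $\ge\tau_0=(i,\nu-i)$ are those that begin with a multiple of $i$. So $(\theta_i\f)_\nu=F_{\ge\tau_0}$. By Proposition 2.2, Lemma 3.1 and reversal,
\[L_i=\sum_{n\ge1}\theta_i^{(n)}\f_{\nu-ni,\cz}\quad\text{and}\quad R_i=\sum_{n\ge1}\f_{\nu-ni,\cz}\,\theta_i^{(n)}\quad\text{are based.}\tag{3.2}\]

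\nd{3.2} We now compare the modules in (3.2).

\nd{Lemma 3.2} {\sl For all $i,k\in I$, there is a based module containing $L_i$ and $R_k$.}

\nd{Proof.} If $i\ne k$, take $J_{\nu,\cz}$ for an order in which $i$ is largest and $k$ is smallest.

Let $i=k$. For $x\in\ker r_i=(\f\theta_i)^\perp$ put $Fx=\theta_ix-v^{i\cdot|x|}x\theta_i$. The derivation rules give
\[Fx\in\ker r_i,\qquad \ir(Fx)=(1-v^{2i\cdot|x|})x+v_i^2F(\ir x).\]
Put $\mu(\beta)=-2\,i\cdot\beta/i\cdot i$ and $F^{(n)}=F^n/[n]_i!$. Let $x,y\in\ker r_i\cap\ker\ir$ have weight $\beta$, and write $\mu=\mu(\beta)$. Induction on $n$ gives
\[\ir(F^nx)=v_i^{n-1}[n]_i\,(1-v_i^{-2(\mu-n+1)})\,F^{n-1}x.\]
Hence $F^{(n)}x$ is orthogonal to $\theta_i^{n+1}\f+\f\theta_i$, and
\[(F^{(n)}x,F^{(n)}y)=(x,y)\prod_{s=1}^n\frac{1-v_i^{-2(\mu-s+1)}}{1-v_i^{-2s}}.\tag{3.3}\]

For $n\ge1$ put $N^n=R_i+\sum_{t\ge n}\theta_i^{(t)}\f_{\nu-ti,\cz}$, and let $n_0=\max(1,-\mu(\nu))$. We show by descending induction that $N^n$ is based for $n\ge n_0$. For large $n$ it equals $R_i$.

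Put $\beta=\nu-ni$, and let $B^0$ be the set of elements of $B_\beta$ that lie in neither $\theta_i\f$ nor $\f\theta_i$. By (3.2) in weight $\beta$, the other elements of $B_\beta$ span $(\theta_i\f+\f\theta_i)_\beta$, and
\[N^n=N^{n+1}+\sum_{b\in B^0}\cz\,\theta_i^{(n)}b.\]
Let $h(b)$ be the component of $b\in B^0$ orthogonal to $\theta_i\f+\f\theta_i$. The $h(b)$ are almost orthonormal and lie in $\ker r_i\cap\ker\ir$. The component of $\theta_i^{(n)}b$ orthogonal to $N^{n+1}$ is $F^{(n)}h(b)$. Since $n\le\mu(\nu)+2n=\mu(\beta)$, these components are almost orthonormal by (3.3). Lemma 1.2 completes the induction.

If $n_0=1$, then $N^1\supset L_i+R_i$ and we are done. Suppose that $n_0>1$. Regard $\f$ as the Verma module of highest weight $0$, on which $F_i$ acts by left multiplication by $\theta_i$. The divided powers of $E_i$ and $F_i$ preserve $\f_\cz$ [L2, 3.1.9]. The quotient by the submodule $\f\theta_i$ is integrable for $E_i,F_i$, by the Serre relations. In an integrable $U_{v_i}(\mathfrak{sl}_2)$-module, a vector $u$ of weight $-n<0$ satisfies
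\[u=\sum_{t\ge n}(-1)^{t-n}\begin{bmatrix}t-1\\t-n\end{bmatrix}_iF_i^{(t)}E_i^{(t)}u\]
(see [K, \S6.1]). The space $\f_\nu$ has weight $-n_0$. So $N^{n_0}=\f_{\nu,\cz}$, which contains $L_i$ and $R_i$. \qed

\nd{Theorem 3.3} {\sl The module $\f_{\nu,\cz}$ is based.}

\nd{Proof.} Let $B_i$ and $B'_k$ be good bases of $L_i$ and $R_k$. By Lemmas 3.2 and 1.1(a), for all $i,k$ these two sets lie, up to signs, in a single good basis.

Let $b\in B_i$. By (3.2), $b$ occurs in the expansion of some monomial in divided powers that lies in $L_i$. This monomial also lies in some $R_k$. Comparing its two expansions gives $b\in\pm B'_k$. Therefore, for any $j$ and any $b'\in B_j$, either $b'=\pm b$ or $(b,b')\equiv0$. So the union of the $B_i$, taken modulo signs, is almost orthonormal. It spans $\sum_iL_i=\f_{\nu,\cz}$. \qed

\medskip
In particular the form is nondegenerate on every subspace. For $\bc=(b)$ with $b\in B_\nu\setminus J_\nu$, put $E^\bc=\pi(b)$ and $\ce^\bc=b$. Then (3.1) holds for this type too, by Lemma 1.1(b).

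\nd{3.3} By Lemma 1.1(a), the elements of good bases are the bar-invariant homogeneous $x\in\f_\cz$ with $(x,x)\equiv1$. They form Lusztig's signed basis [L2, 14.2.3]. The canonical basis $\B$ contains one element of each pair $\pm x$, and has the following property [L2, 14.3.2, 14.4.3]. Each $\theta_i^n\f$ is spanned by a subset of $\B$, and there is a bijection $b\mapsto b'$ from $\B\setminus\theta_i\f$ onto $\B\cap\theta_i^n\f\setminus\theta_i^{n+1}\f$ such that
\[\theta_i^{(n)}b\in b'+\theta_i^{n+1}\f.\tag{3.4}\]
From now on we take $B_\nu=\B_\nu$. Let $\B^*=\{b^*\}$ be the dual basis.

Let $D_i^{(n)}$ be the adjoint of left multiplication by $\theta_i^{(n)}$. For $x\ne0$, let $\varepsilon_i(x)$ be the largest $n$ with $D_i^{(n)}x\ne0$. Call a homogeneous basis $X\ni1$ a \emph{string basis} (compare [BZ]) if, for all $i$ and $n$, the map $D_i^{(n)}$ sends $\{x\in X\mid\varepsilon_i(x)=n\}$ injectively into $X$. By (3.4), $\B^*$ is a string basis.

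Let $i_1,i_2,\dots$ run cyclically through $I$. For a finitely supported sequence $\ba$ put $\theta^\ba=\theta_{i_1}^{(a_1)}\theta_{i_2}^{(a_2)}\cdots$. For homogeneous $x\ne0$, let $\ba(x)$ be the lexicographically largest $\ba$ with $(x,\theta^\ba)\ne0$. It is found by applying the largest possible $D_{i_1}^{(a_1)},D_{i_2}^{(a_2)},\dots$ in turn, and it has length at most $|I|\hgt|x|$. For $b\in\B$ we write $\ba_b=\ba(b^*)$.

\nd{Lemma 3.4} {\sl {\rm(a)} The transition matrix between two string bases is unitriangular after reordering its rows and columns.

{\rm(b)} Each $\theta^\ba$ is a combination of the $b\in\B$ with $\ba_b\ge\ba$, with bar-invariant coefficients in $\cz$. If $\ba_b=\ba$, the coefficient of $b$ is $1$.}

\nd{Proof.} On a string basis, the map $x\mapsto\ba(x)$ is injective and $(x,\theta^{\ba(x)})=1$. So for $y=\sum c_xx\ne0$, the sequence $\ba(y)$ is the largest $\ba(x)$ with $c_x\ne0$, and $(y,\theta^{\ba(y)})$ is the corresponding coefficient. This gives (a). For (b), the coefficient of $b$ is $(b^*,\theta^\ba)$. \qed

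\sect{4. Root vectors}

\nd{4.1} We define a basis $\E_\beta$ of $C_\beta$ using only (2.1) and the form. List the monomials $\theta^\ba$ of weight $\beta$ and length at most $|I|\hgt\beta$ in decreasing lexicographic order. Apply $\pi$, and discard each term that lies in the span of its predecessors. Let $m_1,\dots,m_t$ remain.

Suppose that $e_1,\dots,e_{j-1}$ are defined. Let $\sum_{k<j}g_{jk}e_k$ be the orthogonal projection of $m_j$ onto their span. Put
\[e_j=m_j-\sum_{k<j}c_{jk}e_k,\qquad\text{where }c_{jk}=\overline{c_{jk}}\in\cz\text{ and }c_{jk}\equiv g_{jk}.\]
Let $\E_\beta=\{e_1,\dots,e_t\}$.

\nd{Proposition 4.1} {\sl The procedure is well defined, and $\E_\beta=\{\pi(b)\mid b\in\B_\beta\setminus J_\beta\}$.}

\nd{Proof.} Number the elements $b_1,b_2,\dots$ of $\B_\beta\setminus J_\beta$ by decreasing $\ba_b$. By Lemma 3.4(b),
\[m_j=\pi(\theta^{\ba_{b_j}})=\pi(b_j)+\sum_{k<j}c'_{jk}\pi(b_k)\]
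with bar-invariant $c'_{jk}\in\cz$. If $e_k=\pi(b_k)$ for all $k<j$, then Lemma 1.1(b) gives $g_{jk}\equiv c'_{jk}$. Hence $e_j=\pi(b_j)$. \qed

\nd{4.2} Let $\alpha\in\N[I]$ be indivisible. Put
\[C^\alpha=\Q(v)\oplus\bigoplus_{n\ge1}C_{n\alpha},\qquad \E^\alpha=\{1\}\cup\bigcup_{n\ge1}\E_{n\alpha}.\]
By convexity, $C^\alpha$ is a subalgebra of $\bigoplus_n\f_{n\alpha}$, and $\bigoplus_nJ_{n\alpha}$ is an ideal. So $\pi$ is multiplicative on $\bigoplus_n\f_{n\alpha}$. The structure constants of $\E^\alpha$ are therefore structure constants of $\B$, and so are bar-invariant elements of $\cz$.

Put $r^\alpha=\sum_{s,t\ge0}r_{(s\alpha,t\alpha)}$. Coassociativity gives $r^\alpha(C^\alpha)\subset C^\alpha\otimes C^\alpha$. A sum of weights $\preceq\alpha$ lies on the ray of $\alpha$ only if each summand does, so $r^\alpha$ is multiplicative on $C^\alpha$.

The character of $\f$ is $\prod_{\beta>0}(1-e^\beta)^{-\mult\beta}$, where $\mult$ denotes root multiplicity [L2, 33.1.3]. By Proposition 2.2 it is also the product of the characters of the $C^\alpha$. Taking logarithms, we get
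\[1+\sum_{n\ge1}|\E_{n\alpha}|\,t^n=\prod_{n\ge1}(1-t^n)^{-\mult(n\alpha)}.\tag{4.1}\]
So only rays that contain roots contribute. We call a ray \emph{real}, \emph{isotropic} or \emph{hyperbolic} according as $\alpha\cdot\alpha$ is positive, zero or negative.

\nd{4.3 Real and isotropic rays.} We reduce these by reflections, in the manner of [BKT]. Let $T_i=T''_{i,1}$ be Lusztig's symmetry. It restricts to an isometric algebra isomorphism from $K=\ker\ir$ onto $K'=\ker r_i$ [L2, 38.1.6, 38.2.1]. It maps the nonzero orthogonal projections of elements of $\B$ to $K$ bijectively onto the nonzero orthogonal projections of elements of $\B$ to $K'$ [L3, Theorem 1.2].

Let $\lambda$ be a homomorphism from $\Z[I]$ to a totally ordered abelian group, with $\lambda(\nu)=0$. Put $J^\lambda_\nu=\sum_{\lambda(\beta)>0}\f_\beta\f_{\nu-\beta}$ and $C^\lambda_\nu=(J^\lambda_\nu)^\perp$. Let $\E^\lambda_\nu$ be the set of nonzero orthogonal projections of elements of $\B_\nu$ to $C_\nu^\lambda$.

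\nd{Lemma 4.2} {\sl If $\lambda(i)>0$, then $T_i\E^\lambda_\nu=\E^{\lambda s_i}_{s_i\nu}$. If $\lambda(i)<0$, the same holds with $T_i^{-1}$.}

\nd{Proof.} It suffices to treat $\lambda(i)>0$. Then $(\theta_i\f)_\nu\subset J^\lambda_\nu$, so $C^\lambda_\nu\subset K$. Since $\f=K\oplus\theta_i\f=\sum_n\theta_i^nK$, we have
\[\f_\beta\f_\gamma\subset\theta_i\f+\sum_{n\ge0}K_{\beta+ni}K_{\gamma-ni}.\]
So $C^\lambda_\nu$ is the orthogonal complement in $K_\nu$ of $\sum_{\lambda(\beta)>0}K_\beta K_{\nu-\beta}$. As $\lambda s_i(i)<0$, the mirror argument describes $C^{\lambda s_i}_{s_i\nu}$ in the same way inside $K'$. Hence $T_iC^\lambda_\nu=C^{\lambda s_i}_{s_i\nu}$. The projection to $C_\nu^\lambda$ factors through the projection to $K$, and the lemma follows. \qed

\medskip
We also use the following result of Beck and Nakajima [BN, \S3, Theorem 3.13]. In affine type, with distinguished vertex $0$, the algebra $\f$ has a basis of elements $E_+SE_-$. Here $S$ is a product, over the vertices $j\ne0$, of Schur functions in imaginary root vectors. The factors $E_+$ and $E_-$ are ordered products of divided powers of real root vectors, whose roots are respectively positive and negative modulo $\delta$. The basis elements with $(E_+,E_-)\ne(1,1)$ are orthogonal to every $S$. Each $S$ differs from an element of $\B$ by a combination of such basis elements.

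\nd{Proposition 4.3} {\sl Suppose that the ray of $\alpha$ contains a root, and that $\alpha\cdot\alpha\ge0$. There is a product $T$ of symmetries $T_i^{\pm1}$ such that
\begin{itemize}
\item[(1)] if $\alpha\cdot\alpha>0$, then $\E^\alpha=\{T\theta_j^{(n)}\mid n\ge0\}$ for some $j\in I$;
\item[(2)] if $\alpha\cdot\alpha=0$, then $\E^\alpha=\{TS\}$, where $S$ runs over the products of Schur functions of an affine subdiagram.
\end{itemize}}

\nd{Proof.} Replace $I$ by the support of $\alpha$. Call the class of $\beta$ in $\Z[I]/\Z\alpha$ positive if $\beta+N\alpha\succ\alpha$ for large $N$. By convexity this makes $\Z[I]/\Z\alpha$ a totally ordered group. If $\lambda$ is the quotient map, then $\E_{n\alpha}=\E^\lambda_{n\alpha}$.

A sequence of simple reflections carries $\alpha$, through positive roots, to a simple root or to the root $\delta$ of an affine subdiagram $I'$ [Kac, 5.1, 5.7]. At each step the kernel of the current $\lambda$ is spanned by the current root. So $\lambda(i)\ne0$ for the reflection $s_i$ that is used, and Lemma 4.2 applies. This proves (1).

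In case (2), further reflections in $I'\setminus\{0\}$ make $\lambda(j)>0$ for all $j\in I'\setminus\{0\}$. The elements $E_+SE_-$ of weight $n\delta$ with $(E_+,E_-)\ne(1,1)$ then lie in $J^\lambda_{n\delta}$. By (4.1) and the Weyl invariance of multiplicities, $\dim C^\lambda_{n\delta}$ is the number of $S$ of weight $n\delta$. So those elements span $J^\lambda_{n\delta}$, and the $S$ span $C^\lambda_{n\delta}$. The quoted result now gives $\E^\lambda_{n\delta}=\{S\}$. \qed

\nd{4.4 Hyperbolic rays.} Let $\alpha\cdot\alpha<0$. Call $p\in\E^\alpha\setminus\{1\}$ \emph{prime} if $\pm p$ is not a product of two elements of $\E^\alpha\setminus\{1\}$.

\nd{Proposition 4.4} {\sl A product of elements of $\E^\alpha$ lies in $\pm\E^\alpha$. Each element of $\E^\alpha$ is, up to sign, the product of a unique sequence of primes.}

\nd{Proof.} We use induction on the total weight $N\alpha$. In smaller weights, products lie in $\pm\E^\alpha$. By adjointness, the structure constants of $r^\alpha$ in those weights lie in $\co$.

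Let $x,y,x',y'\in\E^\alpha\setminus\{1\}$ satisfy $|xy|=|x'y'|=N\alpha$ and $\hgt|x|\le\hgt|x'|$. Write $r^\alpha x=\sum x_1\otimes x_2$ and $r^\alpha y=\sum y_1\otimes y_2$, with all factors in $\co\,\E^\alpha$. Then
\[(xy,x'y')=\sum v^{|x_2|\cdot|y_1|}(x_1y_1,x')(x_2y_2,y').\]
By induction, every pairing on the right lies in $\co$. Since $\alpha\cdot\alpha<0$, a term is $\equiv0$ unless $|x_2|=0$ or $|y_1|=0$. In a nonzero term with $|y_1|=0$ we have $|x_1|=|x'|$, which forces $|x_2|=0$. Therefore
\[(xy,x'y')\equiv\sum_{|y_1|=|x'|-|x|}(xy_1,x')(y_2,y').\tag{4.2}\]

If $|x|=|x'|$, the right side is $\equiv\delta_{xx'}\delta_{yy'}$. In particular $(xy,xy)\equiv1$. The coefficients of $xy$ in $\E^\alpha$ are bar-invariant, so Lemma 1.1(a) gives $xy\in\pm\E^\alpha$.

If $|x|\ne|x'|$ and $x'$ is prime, the right side of (4.2) is $\equiv0$, because $xy_1$ is an $\co$-combination of elements that are not prime. So for primes $p,p'$, the equality $py=\pm p'y'$ implies $p=p'$ and $y=y'$. Uniqueness of factorization follows by induction, and existence is clear. \qed

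\sect{5. The signs}

In symmetric type the signs could be fixed by positivity. To treat all types, we compare $\B^*$ with the simple modules of KLR algebras.

\nd{5.1} An \emph{atom} is a prime on a hyperbolic ray, or any element of some $\E_\beta$ on another ray. A \emph{shape} is a sequence $\sigma=(\beta_1\succeq\dots\succeq\beta_l)$ in which proportional entries occur only on hyperbolic rays. Adding up proportional entries gives a type $\tau$. We call $\kappa=(\tau,l)$ the \emph{class} of $\sigma$, and we order the classes of a given weight lexicographically. Let $\rho_\kappa$ be the direct sum of the $r_\sigma$ over the shapes of class $\kappa$.

A \emph{word} is a sequence $\bp=(p_1,\dots,p_l)$ of atoms whose weights form a shape. By Proposition 4.4, the products $E^\bp=p_1\cdots p_l$ are the elements $E^\bc$ of Section 3, up to signs. Hence there is a bijection $\bp\mapsto b_\bp$ onto $\B$, and there are signs $\epsilon_\bp$, such that
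\[E^\bp\in\epsilon_\bp b_\bp+F_{>\tau},\]
where $\tau$ is the type of $\bp$. The space $F_{>\tau}$ is spanned by the $b_{\bp'}$ of larger type. For words of length one, $\epsilon_\bp=1$.

\nd{Proposition 5.1} {\sl We have $\epsilon_\bp=1$ for every word $\bp$.}

\medskip
We first need two formulas. For an atom $p=\pi(b)$ put $p^*=b^*$, and let $A_\beta\subset C_\beta$ be spanned by the $p^*$ of weight $\beta$. If $\beta\cdot\beta\ge0$, then $A_\beta=C_\beta$. If $\beta\cdot\beta<0$, then $A_\beta$ is the orthogonal complement in $C_\beta$ of the non-prime elements. So it consists of the $x\in C_\beta$ with no prefix $\sim\beta$ other than $\beta$.

For a word $\bp$ of class $\kappa$,
\[\rho_\kappa(b_\bp^*)=\epsilon_\bp\,p_1^*\otimes\dots\otimes p_l^*,\qquad\rho_{\kappa'}(b_\bp^*)=0\quad(\kappa'>\kappa).\tag{5.1}\]
Indeed, let $y_1,\dots,y_{l'}\in\B$ have a shape of class $(\tau',l')\ge\kappa$. Modulo $F_{>\tau'}$, their product is $\pi(y_1)\cdots\pi(y_{l'})$. This is $0$ or $\pm E^{\bp'}$, where $\bp'$ has type $\tau'$ and length at least $l'$. The length is $l'$ only if every $\pi(y_j)$ is an atom. In that case $\bp'=(\pi(y_j))_j$ and the sign is $+$. Pairing with $b_\bp^*$ gives (5.1).

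Next, for a shape of class $\kappa$ and $x_j\in A_{\beta_j}$,
\[\rho_\kappa(x_1\cdots x_l)=\sum_wv^{-d(w)}x_{w(1)}\otimes\dots\otimes x_{w(l)},\qquad\rho_{\kappa'}(x_1\cdots x_l)=0\quad(\kappa'>\kappa).\tag{5.2}\]
Here $w$ permutes the indices within each ray, $d(1)=0$, and $d(w)>0$ for $w\ne1$. To see this, Lemma 2.1 reduces us to one hyperbolic ray. There $r^\alpha x_j=x_j\otimes1+1\otimes x_j$, and each crossing contributes $v^{\beta_s\cdot\beta_t}$, with a negative exponent.

\nd{5.2} Consider the KLR algebras of $(I,\cdot)$ over a field. A finite dimensional graded module $M$ defines $[M]\in\f$: the pairing $([M],\theta_{j_1}\cdots\theta_{j_n})$ is the graded dimension of the weight space of $M$ indexed by $(j_1,\dots,j_n)$, with degree one counted as $v^{-1}$. We use the following results from [KL1, \S\S2.5, 2.6, 3.2] and [KL2].
\begin{itemize}
\item Induction $\circ$ and restriction $\Res_\sigma$ are exact. They correspond to the product and to $r_\sigma$, and induction is left adjoint to restriction. The simple modules of a tensor product of these algebras are the outer products of simple modules.
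\item Every simple module is a shift of a self-dual one. The classes of the self-dual simple modules form a string basis, which is a $\cz$-basis of $\bigoplus\cz b^*$. Their pairings with elements of $\B$ are bar-invariant.
\end{itemize}
Call a self-dual simple module $L$ of weight $\beta$ \emph{atomic} if $[L]\in A_\beta$. For a sequence $\bL=(L_1,\dots,L_l)$ of atomic modules whose weights form a shape, put $M(\bL)=L_1\circ\dots\circ L_l$.

\nd{Proof of Proposition 5.1.} Fix the total weight $\nu$.

\emph{Step 1: classification of the simple modules.} This refines the argument of [TW]. Let $L$ be simple, and let $\kappa=(\tau,l)$ be the largest class with $\rho_\kappa[L]\ne0$. Choose $\sigma$ of class $\kappa$ with $\Res_\sigma L\ne0$. As $[L]\perp F_{>\tau}$, Lemma 2.1 gives $r_\tau[L]\in\bigotimes C_{\nu_j}$. By 4.2 and the maximality of $l$, we get $r_\sigma[L]\in\bigotimes A_{\beta_j}$. The spaces $A_\beta$ are defined by the vanishing of restrictions. So every composition factor of $\Res_\sigma L$ is a shifted outer product of atomic modules. Taking one in the socle, we see that $L$ is a quotient of a shift of some $M(\bL)$.

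By (5.2), the unshifted module $L_1\boxtimes\dots\boxtimes L_l$ occurs exactly once in $\Res_\sigma M(\bL)$. By adjunction it occurs in the restriction of every simple quotient. So $M(\bL)$ has a simple head, of class $v^{-a(\bL)}[L(\bL)]$ with $L(\bL)$ self-dual.

The classes of atomic modules are linearly independent. So in each shape there are at most as many sequences $\bL$ as words $\bp$. On the other hand, the number of words and the number of self-dual simple modules both equal $\dim\f_\nu$. Hence equality holds in each shape, and $\bL\mapsto L(\bL)$ is a bijection onto the self-dual simple modules.

\emph{Step 2: the transition matrix.} Write $[L(\bL)]=\sum_\bp U_{\bL\bp}b_\bp^*$. The matrix $U$ is bar-invariant and invertible over $\cz$. By (5.1) and (5.2) it is block triangular with respect to classes, and by Step 1 its diagonal blocks $U^\kappa$ are square. Write $U^\beta$ for the block of class $((\beta),1)$. It expresses the atomic classes of weight $\beta$ in terms of the $p^*$.

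Fix $\kappa$. Put $V_{\bL\bp}=\prod_jU^{\beta_j}_{L_jp_j}$ if $\bL$ and $\bp$ have the same shape $(\beta_1,\dots,\beta_l)$, and $V_{\bL\bp}=0$ otherwise. By (5.2) we can write
\[\rho_\kappa[L(\bL)]=\sum_{\bL'}N_{\bL\bL'}\,[L'_1]\otimes\dots\otimes[L'_l],\qquad v^{-a(\bL)}N_{\bL\bL'}\equiv\delta_{\bL\bL'}.\]
By (5.1), $U^\kappa\operatorname{diag}(\epsilon_\bp)=NV$. So $N$ is bar-invariant and invertible over $\cz$, and hence $\det N=\pm1$. The congruences then give $\sum a(\bL)=0$. Each $N_{\bL\bL}$ is bar-invariant of degree $a(\bL)$, so $a(\bL)\ge0$. Thus every $a(\bL)$ is $0$, and $N$ is the identity matrix. We conclude that
\[U^\kappa=V\operatorname{diag}(\epsilon_\bp).\]

\emph{Step 3: the signs.} A \emph{transversal} of a square matrix is a bijection between its rows and columns along which all entries are nonzero. By Lemma 3.4(a), $U$ has exactly one transversal, and its entries equal $1$. Since $U$ is block triangular, the same is true of each diagonal block.

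Let $p\mapsto L_p$ be the transversal of $U^\beta$. The entry of $U^\kappa$ in row $(L_{p_1},\dots,L_{p_l})$ and column $\bp$ is $\epsilon_\bp$. These entries form a transversal of $U^\kappa$, so they all equal $1$. \qed

\medskip
Call a simple module $L$ of weight $\beta$ \emph{semicuspidal} if $[L]\in C_\beta$, and \emph{cuspidal} if its prefixes other than $\beta$ are all $\prec\beta$. Step 1 also proves the following.

\nd{Corollary 5.2} {\sl Over any field, the semicuspidal simple modules on a hyperbolic ray are, up to shift, the heads of the modules $L_1\circ\dots\circ L_l$, where the $L_j$ are cuspidal simple modules on that ray. Different sequences give different modules.} \qed

\sect{6. Kac--Moody canonical bases}

\nd{6.1} Let $\mathcal M$ be the set of sequences $\bc=(e_1,\dots,e_k)$ with $e_j\in\E_{\nu_j}$ and $\nu_1\succ\dots\succ\nu_k$. Let $\ba_j$ be the exponent sequence of the monomial from which $e_j$ was obtained in 4.1. Put
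\[E^\bc=e_1\cdots e_k,\qquad\mathfrak m_\bc=\theta^{\ba_1}\cdots\theta^{\ba_k}.\]
We order the elements of $\mathcal M$ of a given weight first by type, and then lexicographically by $(\ba_1,\dots,\ba_k)$.

\nd{Theorem 6.1} {\sl For every Cartan datum and every convex order, the following statements hold.
\begin{itemize}
\item[(1)] On a real ray of roots, $\E^\alpha$ consists of the divided powers of one root vector. On an isotropic ray of roots, it consists of products of Schur functions, as in Proposition 4.3. On a hyperbolic ray, it is a free monoid under multiplication. The number $P_n$ of its generators of weight $n\alpha$ is given by
\[1-\sum_{n\ge1}P_nt^n=\prod_{n\ge1}(1-t^n)^{\mult(n\alpha)}.\]
\item[(2)] The set $\{E^\bc\mid\bc\in\mathcal M\}$ is an almost orthonormal $\Z[v,v^{-1}]$-basis of $\f_\cz$.
\item[(3)] We have $\mathfrak m_\bc\in E^\bc+\sum_{\bc'>\bc}\cz E^{\bc'}$ and $\overline{E^\bc}\in E^\bc+\sum_{\bc'>\bc}\cz E^{\bc'}$.
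\item[(4)] For each $\bc$ there is a unique bar-invariant element
\[\ce^\bc=E^\bc+\sum_{\bc'>\bc}\zeta^\bc_{\bc'}E^{\bc'},\qquad\zeta^\bc_{\bc'}\in v^{-1}\Z[v^{-1}].\]
The set $\{\ce^\bc\mid\bc\in\mathcal M\}$ is the canonical basis $\B$.
\item[(5)] If $i\cdot i=2$ for all $i$, then $\zeta^\bc_{\bc'}\in v^{-1}\N[v^{-1}]$.
\end{itemize}}

\nd{Proof.} (1) The first two assertions are Proposition 4.3. If $\bp$ is a sequence of primes on one hyperbolic ray, Proposition 5.1 gives $E^\bp=\pi(b_\bp)\in\E^\alpha$. With Proposition 4.4, this shows that $\E^\alpha$ is free on the primes. The formula for $P_n$ then follows from (4.1).

(2) By Proposition 4.1, the $E^\bc$ are the elements so denoted in Section 3. Apply Proposition 2.2.

(3) The first relation follows from Proposition 2.2(3) and the formula for $m_j$ in the proof of Proposition 4.1. Since the $\mathfrak m_\bc$ are bar-invariant, it implies the second.

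(4) Existence is (3.1), and $\ce^\bc\in\pm\B$. By (1), each $E^\bc$ equals some $E^\bp$, so Proposition 5.1 gives $\ce^\bc\in\B$. By (3), a bar-invariant element with all coefficients in $v^{-1}\Z[v^{-1}]$ is zero, which proves uniqueness.

(5) Let $\bc'=(\pi(b_1),\dots,\pi(b_k))$ have type $\tau$. By Proposition 2.2 and (2.2), the element dual to $E^{\bc'}$ is $b_1^*\cdots b_k^*$. So $\zeta^\bc_{\bc'}$ is the coefficient of $b_1\otimes\dots\otimes b_k$ in $r_\tau(\ce^\bc)$. In symmetric type this lies in $\N[v,v^{-1}]$, by [L2, 14.4.13]. \qed

\nd{Remark.} Order the primes on a hyperbolic ray, and take their Lyndon words as root vectors. Every element of $\E^\alpha$ is uniquely a weakly decreasing product of Lyndon words. By (4.1), there are exactly $\mult(n\alpha)$ Lyndon words of weight $n\alpha$. Thus $\mathcal M$ is the set of finitely supported $\N$-valued functions on the positive roots counted with multiplicities, as for a classical PBW basis.

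\nd{6.2 Wild quivers.} Let $Q$ be any quiver without oriented cycles, and take a convex order given by a slope as in 2.1. Let $\mathcal H^*$ be the twisted Ringel--Hall algebra of $Q$ over $\mathbb F_q$, in the notation of [LXZ, 1.2]. The specialization of $\f_\cz$ at $v=\sqrt q$ embeds in $\mathcal H^*$, compatibly with $r$ [G]. Call a representation $M$ \emph{semistable} if every nonzero quotient has dimension vector $\preceq\underline{\dim}\,M$. Put
\[\mathbf 1^{ss}_\nu=v^{-\hgt\nu+\langle\nu,\nu\rangle}\sum_{\substack{M\text{ semistable}\\ \underline{\dim}\,M=\nu}}u_{[M]}.\]

\nd{Proposition 6.2} {\sl If $\mathbf 1^{ss}_\nu\ne0$, it is the specialization of an element of $\E_\nu$.}

\nd{Proof.} For a suitable numbering of the vertices, the same sum over all $M$ of dimension $\nu$ is the specialization of $y=\theta_1^{(\nu_1)}\cdots\theta_n^{(\nu_n)}$ [LXZ, 6.4]. By (3.4), $y\in\B$. The Harder--Narasimhan recursion [R] shows that $\mathbf 1^{ss}_\nu$ is the specialization of an element $x\in y+J_{\nu,\cz}$ that does not depend on $q$. In $r(u_{[M]})$, the first tensor factors are quotients of $M$. So for $\beta\succ\nu$, the element $r_{(\beta,\nu-\beta)}x$ vanishes at every $v=\sqrt q$. Hence $x\in C_\nu$, and $x=\pi(y)$. \qed

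\medskip
For the Kronecker quiver, oriented as in [LXZ] and with $1\succ2$, this gives the root vectors $E_{(n+1,n)}$, $E_{n\delta}$ and $E_{(n,n+1)}$ of [LXZ, \S3].

Now add a third arrow, so that the quiver is wild, and let $\alpha=(1,1)$. The multiplicities of $\alpha,2\alpha,3\alpha,4\alpha$ are $1,1,3,6$. So the numbers of primes of these weights are $1,1,2,3$. The first two primes are
\[p_1=\theta_2\theta_1-v^{-3}\theta_1\theta_2,\qquad p_2=\pi(\theta_2^{(2)}\theta_1^{(2)}),\]
which specialize to $\mathbf 1^{ss}_\alpha$ and $\mathbf 1^{ss}_{2\alpha}$. The set $\E_{3\alpha}$ consists of $p_1^3$, $p_1p_2$, $p_2p_1$ and two new primes.

\end{document}
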